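\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\wt}{\widetilde}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Br}{\operatorname{Br}}

\title{Admissible affine arrangements are $K(\pi,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the admissible affine arrangements of Goldman and Huang are $K(\pi,1)$, by exchanging the points of a configuration with the branch points of the surface on which they move. The proof works in all dimensions and assumes no conjecture. A separate argument makes their theorem on injective metrics unconditional as well.
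\end{abstract}

\maketitle

\section{Introduction}

For a locally finite family $\ca$ of affine hyperplanes of $\R^n$, put
$$M(\ca)=\C^n\setminus\bigcup_{H\in\ca}(H\otimes\C).$$
One says that $\ca$ is $K(\pi,1)$ when $M(\ca)$ is aspherical. This holds for central simplicial arrangements \cite{Del}, supersolvable arrangements \cite{Ter}, certain line arrangements \cite{Falk}, and affine reflection arrangements \cite{PS}. Goldman and Huang \cite{GH} added a class defined by a local condition. A \emph{vertex} of $\ca$ is an intersection of hyperplanes that is a single point, and $\ca_x$ denotes the set of hyperplanes through $x$.

\begin{definition}\label{def:adm}
An arrangement $\ca$ with at least one vertex is \emph{admissible} if the following holds at every vertex $x$. After translating $x$ to the origin, the coordinates can be partitioned into blocks so that $\ca_x$ is a product with one of these factors in each block (always $i\neq j$):
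\begin{enumerate}
\item (type $B$) the hyperplanes $x_i=0$ and $x_i=\pm x_j$;
\item (type $D$) the hyperplanes $x_i=\pm x_j$;
\item (skewed type $A$) the hyperplanes $x_i=0$ and $\varepsilon_ix_i=\varepsilon_jx_j$, for fixed signs $\varepsilon_i$.
\end{enumerate}
\end{definition}

The existence of a vertex is tacit in \cite{GH}; without it the condition is vacuous. Call $\ca$ \emph{complete} if its chambers are bounded, and of \emph{finite shape} if they have finitely many isometry types. An admissible arrangement invariant under a lattice of translations has both properties. By \cite[Theorems 1.2 and 3.18]{GH}, a complete admissible arrangement of finite shape is $K(\pi,1)$, provided that $n\le4$ or that a conjecture of Haettel on the Artin group of type $D_n$ holds. We need none of these provisos.

\begin{thm}\label{thm:main}
Every admissible arrangement, in any dimension, is $K(\pi,1)$.
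\end{thm}

The proof has three steps. First, admissibility forces $M(\ca)$ to be a product in which every factor of dimension $m\ge3$ covers the space of $m$ distinct points in a planar orbifold with $k\le2$ cone points of order two. Second, we let the cone points move too. The resulting space fibers in two ways, so the problem for $m$ points and $k$ cone points is equivalent to the problem for $k$ points and $m$ cone points. Third, since $k\le2$, we are left with a product of two surfaces from which some orthogonal, totally geodesic surfaces have been removed. This is aspherical by a theorem of Allcock. No Artin groups, posets or injective metrics are involved.

Goldman and Huang obtain asphericity from a metric statement about the Falk complex $\F_\ca$, under the same provisos. Theorem~\ref{thm:main} does not depend on that statement, but we prove it too, so as to recover all of \cite[Theorem 3.18]{GH}.

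\begin{thm}\label{thm:inj}
If $\ca$ is admissible, complete and of finite shape, then $(\F_\ca,d_\infty)$ is an injective metric space.
\end{thm}

Here we keep the strategy of \cite{GH}, which is to check Haettel's criteria \cite{Hae} at the vertices. Their case analysis in skewed type $A$ is replaced by a planar separation lemma, and Haettel's conjecture follows from a count of winding numbers.

\subsection*{Earlier work}
The orbifold view of the classical reflection arrangements is due to Allcock \cite{All02}. Roushon \cite{Rou} studies the asphericity of orbifold configuration spaces, and derives the case of the plane with two cone points of order two from the known result for $\wt D_n$. With one cone point, our exchange amounts to Brieskorn's fibration in type $D_n$ \cite{Bri}, in the form given by Crisp and Paris \cite{CP}. It is remarked in \cite{GH} that fibrations suffice when type $D$ does not occur. The preprint \cite{Ope} announces the $K(\pi,1)$ conjecture for all Artin groups, but most admissible arrangements are not reflection arrangements. We use neither \cite{Ope} nor \cite{PS}.

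The local condition behind Theorem~\ref{thm:inj} was proved in \cite{Hae} for type $B$, in \cite{GH} for skewed type $A$, and in \cite{Hua} for $D_3$ and $D_4$. A companion article on such conditions for many Artin and Shephard groups is announced in \cite{GH26}. We have not seen it, and it may overlap with Section~\ref{sec:local}.

\subsection*{Structure of the article}
Section~\ref{sec:prelim} states the two asphericity results that we quote. Section~\ref{sec:structure} reduces Theorem~\ref{thm:main} to Proposition~\ref{prop:key}, which is proved in Section~\ref{sec:exchange}. Sections~\ref{sec:falk} and~\ref{sec:local} prove Theorem~\ref{thm:inj} and are independent of the preceding three.

\section{Preliminaries}\label{sec:prelim}

\subsection{Configuration spaces}
Let $\Conf_m(\Omega)$ be the space of ordered $m$-tuples of distinct points of $\Omega$.

\begin{thm}[Fadell--Neuwirth \cite{FN}]\label{thm:FN}
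If $\Omega\subseteq\C$ is open and connected, then $\Conf_m(\Omega)$ is connected and aspherical.
\end{thm}

\subsection{Orthogonal arrangements}

\begin{thm}[{Allcock \cite[\S3]{All00}; see also \cite[\S1]{All13}}]\label{thm:All}
Let $V$ be a connected complete Riemannian manifold of nonpositive sectional curvature. Let $\mathcal H$ be a locally finite family of properly embedded, totally geodesic submanifolds of codimension two, any two of which have orthogonal normal planes wherever they meet. Then $V\setminus\bigcup\mathcal H$ is aspherical.
\end{thm}

This does not apply to admissible arrangements directly, since their hyperplanes need not be orthogonal. We use it only in real dimension four, as follows.

\begin{lem}\label{lem:two}
Let $C$ be a connected complete surface of nonpositive curvature. Let $S$ be a set of isometries of $C$ whose graphs form a locally finite family. Suppose that $dg_z=-dh_z$ whenever $g,h\in S$ are distinct and $gz=hz$. Then
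$$\{(z_1,z_2)\in C^2: z_1\ne gz_2\text{ for all }g\in S\}$$
is aspherical.
\end{lem}

\begin{proof}
The graphs are totally geodesic in $C^2$. Where two of them meet, their tangent planes are $\{(Lv,v)\}$ and $\{(-Lv,v)\}$ for a linear isometry $L$. These planes are orthogonal complements, so Theorem~\ref{thm:All} applies.
\end{proof}

\section{The structure of admissible arrangements}\label{sec:structure}

We let $\Isom(\R)=\{z\mapsto\pm z+c: c\in\R\}$ act on $\C$. Given closed discrete sets $P\subseteq\R$ and $S\subseteq\Isom(\R)$ with $gP=P$ for all $g\in S$, put
$$M_m(S,P)=\{z\in(\C\setminus P)^m: z_i\neq gz_j\text{ for all }i<j\text{ and }g\in S\}.$$

\begin{lem}\label{lem:product}
If $\ca$ is admissible, then $M(\ca)$ is homeomorphic to a product of spaces $M_m(S,P)$, where $S$ is a group whenever $m\ge3$.
\end{lem}

\begin{proof}
Since $\ca$ has a vertex, its normal vectors span $\R^n$, so every nonempty intersection of hyperplanes contains a vertex. In particular, every hyperplane is recorded by one of the sets
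$$P_i=\{p\in\R:\{x_i=p\}\in\ca\},\qquad S_{ij}=\{g\in\Isom(\R):\{x_i=gx_j\}\in\ca\},$$
where $i\ne j$. These sets are closed and discrete, and $S_{ji}=S_{ij}^{-1}$. For distinct indices,
\begin{equation}\label{eq:closure}
S_{ij}P_j\subseteq P_i,\qquad S_{ij}S_{jk}\subseteq S_{ik}.
\end{equation}
Indeed, in each case the two hyperplanes on the left meet, so they share a vertex. At that vertex the indices involved lie in one block, and each type in Definition~\ref{def:adm} contains the hyperplane obtained by eliminating $x_j$.

By \eqref{eq:closure}, ``$i=j$ or $S_{ij}\ne\varnothing$'' is an equivalence relation, and $\ca$ is a product over its classes. Consider one class, say $\{1,\dots,m\}$. For $i>1$ choose $g_i\in S_{1i}$ and replace the coordinate $x_i$ by $g_ix_i$. This preserves \eqref{eq:closure} and puts the identity in every $S_{1i}$, hence in every $S_{ij}$. It follows that all $P_i$ are equal to one set $P$, which every element of $S_{ij}$ preserves. This finishes the proof if $m\le2$. If $m\ge3$, we also get $S_{ij}\subseteq S_{ik}$ and $S_{jk}\subseteq S_{ik}$ for all distinct $i,j,k$. So all $S_{ij}$ are equal to one set, which is closed under products and inverses.
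\end{proof}

The next proposition is proved in Section~\ref{sec:exchange}.

\begin{prop}\label{prop:key}
Let $G$ be a discrete subgroup of $\Isom(\R)$, and let $P\subseteq\R$ be closed, discrete and $G$-invariant. Then $M_m(G,P)$ is aspherical for all $m$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a factor $M_m(S,P)$ from Lemma~\ref{lem:product}. For $m=1$ it is a planar domain, and for $m\ge3$ we use Proposition~\ref{prop:key}. For $m=2$, give $\C\setminus P$ the metric $|dz|$ if $P=\varnothing$, the metric $|dz|/|z-p|$ if $P=\{p\}$, and its complete hyperbolic metric otherwise. The elements of $S$ are isometries. Two distinct maps $z\mapsto\pm z+c$ that agree at a point have opposite derivatives, so Lemma~\ref{lem:two} applies.
\end{proof}

\section{Exchanging points and branch points}\label{sec:exchange}

Let $\Omega\subseteq\C$ be open and connected. For $a\in\Conf_k(\Omega)$ put
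$$C_a=\{(t,y)\in\Omega\times\C^k: y_j^2=t-a_j\text{ for }1\le j\le k\}.$$
This is a noncompact Riemann surface, with local coordinate $y_j$ over $a_j$ and $t$ elsewhere. It is connected, because a small loop around $a_j$ changes the sign of $y_j$ alone. Let $X_m(a)\subseteq C_a^m$ be the set of $m$-tuples with distinct $t$-coordinates. It is the complement of a complex hypersurface, hence connected.

\begin{lem}\label{lem:exchange}
For all $a\in\Conf_k(\Omega)$, $w\in\Conf_m(\Omega)$ and $r\ge2$, we have $\pi_rX_m(a)\cong\pi_rX_k(w)$.
\end{lem}

\begin{proof}
Let both tuples vary, and consider
$$Y=\{(w,a,y)\in\Conf_m(\Omega)\times\Conf_k(\Omega)\times\C^{m\times k}: y_{ij}^2=w_i-a_j\text{ for all }i,j\}.$$
The fiber of $Y\to\Conf_k(\Omega)$ over $a$ is $X_m(a)$. After multiplying $y$ by $\sqrt{-1}$, the fiber of $Y\to\Conf_m(\Omega)$ over $w$ is $X_k(w)$. We claim that both maps are fiber bundles. By Theorem~\ref{thm:FN} and the long exact sequences, both groups in the statement are then isomorphic to $\pi_rY$.

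By symmetry it suffices to treat the first map. Fix $a$. Choose smooth functions $\rho_j$ with disjoint compact supports in $\Omega$, such that $\rho_j=1$ near $a_j$. Put
$$\phi_b(t)=t+\sum_j\rho_j(t)(b_j-a_j).$$
For $b$ close to $a$, the map $\phi_b-\mathrm{id}$ is $\frac12$-Lipschitz on $\C$ and vanishes outside $\Omega$. So $\phi_b$ restricts to a homeomorphism of $\Omega$, and $\phi_b(a_j)=b_j$. The ratio
$$\lambda_j(b,t)=\frac{\phi_b(t)-b_j}{t-a_j}$$
equals $1$ near $t=a_j$ and satisfies $|\lambda_j-1|\le\frac12$. Its principal square root is therefore continuous and nonzero. Hence
$$(t,(y_j))\longmapsto\Bigl(\phi_b(t),\bigl(y_j\sqrt{\lambda_j(b,t)}\bigr)\Bigr)$$
is a homeomorphism $C_a\to C_b$ covering $\phi_b$. It and its inverse depend continuously on $b$. Applying it to each of the $m$ points trivializes $Y$ near $a$.
\end{proof}

\begin{lem}\label{lem:small}
If $k\le2$, then $X_m(a)$ is aspherical for all $m$.
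\end{lem}

\begin{proof}
By Lemma~\ref{lem:exchange} we may consider $X_k(w)$ instead. This is a point if $k=0$, and the noncompact surface $C_w$ if $k=1$. Let $k=2$. By uniformization, $C_w$ has a complete conformal metric of constant nonpositive curvature, unique up to scale. The finite group $S=\{\pm1\}^m$, acting by sign changes of the $y_i$, therefore acts by isometries. Its orbits are the fibers of $t$, so $X_2(w)$ is the complement of the graphs of its elements. The stabilizer of a point is trivial unless $t=w_i$ for some $i$, and then it is generated by $y_i\mapsto-y_i$, where $y_i$ is a local coordinate. Thus Lemma~\ref{lem:two} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The group $G$ is trivial, of order two, infinite cyclic or infinite dihedral. After an affine change of coordinate, its orbits in $\C$ are the fibers of
$$q(z)=z,\qquad z^2,\qquad e^{\sqrt{-1}\,z}\qquad\text{or}\qquad\cos z,$$
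respectively. Let $\Omega=q(\C\setminus P)$, and let $a_1,\dots,a_k$ be the critical values of $q$ that lie in $\Omega$. Then $k\le2$. Each $q-a_j$ is one of $z^2$, $-2\sin^2(z/2)$ and $2\cos^2(z/2)$, so it is the square of an entire function $s_j$. We obtain a map
$$f=(q,s_1,\dots,s_k)\colon\C\setminus P\longrightarrow C_a.$$
Take a small disc centered at $t\in\Omega$. In either surface, each component of its preimage is a disc, mapping with degree two if $t$ is some $a_j$ and with degree one otherwise. So $f$ maps components homeomorphically onto components, and is a covering. The preimage of $X_m(a)$ under the covering $f\times\dots\times f$ is $M_m(G,P)$. Lemma~\ref{lem:small} finishes the proof.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\begin{remark}[Examples]
The complements of both families in \cite[Definition 1.4]{GH} have the form $M_n(G,P)$. For $\mathcal H_{k,n}$ take $G=\{\pm z\}$ and $P=\{\pm1,\pm3,\dots,\pm(2k+1)\}$. For $\mathcal K_{k,n}$ take $G=\langle z+2k,\,1-z\rangle$ and $P=\Z$. So these arrangements are $K(\pi,1)$ for all $k$ and $n$. Taking $G=\{\pm z+c:c\in\Z\}$ with $P=\Z$ or $P=\varnothing$ reproves the $K(\pi,1)$ conjecture in types $\wt B_n$ \cite{CMS} and $\wt D_n$ \cite{PS}.
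\end{remark}

\section{The metric on Falk complexes}\label{sec:falk}

\subsection{Injective metric spaces}
A geodesic space is \emph{injective} if every family of pairwise intersecting closed balls has a common point. This property passes to closed balls and to $\ell^\infty$-products. For a graded poset $\mathcal P$ of rank $n$, let $|\mathcal P|_\infty$ be its geometric realization with the following length metric: each maximal chain spans the simplex of $(\R^n,\ell^\infty)$ with successive vertices $(0,\dots,0)$, $(0,\dots,0,1)$, \dots, $(1,\dots,1)$.

\begin{thm}[{Haettel \cite[Theorems 1.14 and 6.3]{Hae}}]\label{thm:Hae}\leavevmode
\begin{enumerate}
\item A complete, simply connected length space is injective if all closed balls of some fixed positive radius are injective.
\item Let $\mathcal P$ be a graded poset of finite rank with a least element. Suppose that any two elements with an upper bound have a join, and that any three elements with pairwise upper bounds have a common upper bound. Then $|\mathcal P|_\infty$ is injective.
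\end{enumerate}
\end{thm}

\subsection{Falk complexes}
For an open face $F$ of $\ca$, let $U_F$ be its open star. This is the chamber containing $F$ of the arrangement of hyperplanes that miss $F$. Put $M_F=\{z\in M(\ca):\operatorname{Re}z\in U_F\}$, and let $\wt M$ be the universal cover of $M(\ca)$.

The complex $\F_\ca$ has an open cell $\tau=(F,K_\tau)$, a copy of $F$, for each $F$ and each component $K_\tau$ of the preimage of $M_F$ in $\wt M$. The cell $(F,K)$ is a face of $(F',K')$ if $F\subseteq\overline{F'}$ and $K\supseteq K'$. The $\ell^\infty$-metrics on the cells induce the length metric $d_\infty$, and the projection $\F_\ca\to\R^n$ is $1$-Lipschitz. For complete $\ca$ this is the Falk complex of \cite[Definition 3.2]{GH}, where $M_F$ is replaced by a homotopy equivalent subcomplex of the Salvetti complex. For a central arrangement $\cb$ we keep the unbounded cells, and write $\F^1_\cb$ for the part of $\F_\cb$ over $[-1,1]^n$, with its length metric.

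The next proposition is proved in Section~\ref{sec:local}.

\begin{prop}\label{prop:local}
If $\cb$ has type $B$, type $D$ or skewed type $A$, then $\F^1_\cb$ is injective.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
We check the hypotheses of Theorem~\ref{thm:Hae}(1). The metric $d_\infty$ is bi-Lipschitz to a piecewise Euclidean metric with finitely many shapes, so it is complete \cite[Chapter I.7]{BH}.

For $z\in\wt M$, let $\tau(z)$ be the cell over the face containing the real part of $z$ for which $z\in K_{\tau(z)}$. Then $z\in K_\tau$ exactly when $\tau$ is a face of $\tau(z)$. In particular $\F_\ca$ is connected, because $\wt M$ is. Given a covering $E\to\F_\ca$, let $E_\tau$ be the set of lifts of $\tau$. The face relations give compatible bijections between these sets, which glue the spaces $K_\tau\times E_\tau$ into a covering of $\wt M$. That covering has a section, which is constant on each connected set $K_\tau$. So $E$ has a section, and $\F_\ca$ is simply connected.

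Let $v$ be a vertex of $\ca$. Scaling towards $v$ shows that the composite inclusion $M_v\subseteq M(\ca)\subseteq M(\ca_v)$ is a homotopy equivalence. Hence, for both $\ca$ and $\ca_v$, the components of the preimage of $M_v$ are universal covers of $M_v$. So each component of the part of $\F_\ca$ over $U_v$ is a copy of the part of $\F_{\ca_v}$ over $U_v$. The latter lies in the part of $\F_{\ca_v}$ over a large cube centered at $v$. This is a rescaled $\ell^\infty$-product of spaces $\F^1_\cb$, so it is injective by Proposition~\ref{prop:local}.

The edges of $\ca$ have finitely many directions, so finite shape gives finitely many chambers up to translation. The number of chambers at a vertex is bounded. Up to translation, there are thus finitely many possibilities for a chamber together with the stars of its vertices. By compactness there is $\varepsilon>0$ such that every $3\varepsilon$-ball of $\R^n$ lies in some $U_v$. Distances in an $\varepsilon$-ball of $\F_\ca$ are computed by paths in the concentric $3\varepsilon$-ball. So every closed $\varepsilon$-ball is isometric to a ball in an injective space, and is injective.
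\end{proof}

\section{The local arrangements}\label{sec:local}

\subsection{Cut curves}
We use the cut curves of Bessis \cite{Bes} and of Crisp and McCammond; see \cite[\S5]{Hae}. Let $\D\subseteq\C$ be the closed unit disc, with marked points $p_1<\dots<p_n$ in $(-1,1)$ and base point $\ell=-1$. Its two \emph{poles} $\pm\sqrt{-1}$ divide $\partial\D$ into a left and a right side. A \emph{cut curve} is an isotopy class of simple arcs that join the poles and avoid the marked points. Write $c\le d$ if $c$ can be drawn to the left of $d$. This defines a poset $L_n$.

Let $\kappa_0<\dots<\kappa_n$ be the curves that cross the real axis once, with $p_1,\dots,p_k$ to the left of $\kappa_k$. The braid group $\Br_n=\langle\sigma_1,\dots,\sigma_{n-1}\rangle$ acts on $L_n$. By cutting the disc, one sees that every chain is a translate of a unique chain $\{\kappa_k\}_{k\in I}$, whose stabilizer is $\Br_I=\langle\sigma_j:j\notin I\rangle$.

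Let $O$ be $\D$ without its poles, where the marked points are either all punctures or all cone points of order two. Accordingly, $N=\pi_1(O,\ell)$ is a free product of $n$ copies of $\Z$ or of $\Z/2$. Give $O$ a complete hyperbolic metric of finite area with geodesic sides, so that the poles are ideal vertices. The universal cover $\pi\colon\wt O\to O$ is a convex subset of $\mathbb H^2$ bounded by complete geodesics, each containing at most one lift of $\ell$.

\begin{lem}\label{lem:geod}
Every cut curve has a geodesic representative. If $c<d$, then the representative of $c$ lies to the left of that of $d$.
\end{lem}

\begin{proof}
The usual argument works with cone points too. The lifts of $c$ have distinct, unlinked ends, and these ends have trivial stabilizers. Straightening the lifts gives disjoint geodesics with trivial stabilizers. They miss the cone points, since a geodesic through a cone point is preserved by a half-turn. So they project to a simple arc $c^*$ avoiding the marked points. An innermost bigon between lifts of $c$ and $c^*$, possibly with ideal corners, has trivial stabilizer, because the lift of $c$ on its boundary does. It therefore projects to a bigon without marked points. Removing bigons isotopes $c$ to $c^*$. Finally, disjoint curves have unlinked lifts, so they stay disjoint when straightened.
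\end{proof}

We use these representatives from now on. For $c\ne\kappa_0$, let $R_c$ be the component of $\D\setminus c$ containing $\ell$. The component of $R_{c_1}\cap\dots\cap R_{c_s}$ containing $\ell$ is the region to the left of a simple arc between the poles. By Lemma~\ref{lem:geod}, this arc represents the meet $c_1\wedge\dots\wedge c_s$. Joins are symmetric, so $L_n$ is a lattice, as shown in \cite{Bes}.

\begin{lem}\label{lem:plane}
Let $c_1,c_2,c_3\neq\kappa_0$ and $R_i=R_{c_i}$. If an interior point $z$ of $\D$ can be joined to $\ell$ in each $R_i\cap R_j$, then it can be joined to $\ell$ in $R_1\cap R_2\cap R_3$.
\end{lem}

\begin{proof}
By Eilenberg's criterion \cite{Eil}, a compact set $Z\subseteq\C\setminus\{z,\ell\}$ fails to separate $z$ from $\ell$ exactly when $(\zeta-z)/(\zeta-\ell)$ has a continuous logarithm on $Z$. The sets $Z_i=\D\setminus R_i$ are compact and connected, and contain the right side. Choose logarithms on the three sets $Z_i\cup Z_j$ with the same value at $\zeta=1$. They agree on each $Z_i$, so they define a logarithm on $Z_1\cup Z_2\cup Z_3$. Hence some path from $z$ to $\ell$ avoids this union. It first meets $\partial\D$ in the left side, and from there we follow that side to $\ell$.
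\end{proof}

\subsection{A Helly property}
Let $N_c\le N$ be the subgroup represented by loops in $R_c$, and let $N_{\kappa_0}=1$. Identify $N$ with the orbit $\pi^{-1}(\ell)$. The left cosets of $N_c$ are then the intersections of this orbit with the components of $\pi^{-1}(R_c)$. These components are convex.

\begin{prop}\label{prop:helly}\leavevmode
\begin{enumerate}
\item $N_c\cap N_d=N_{c\wedge d}$.
\item If three cosets $g_iN_{c_i}$ meet pairwise, then they have a common element.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements are trivial if one of the curves is $\kappa_0$. For (1), convexity shows that the geodesic loop representing an element of $N_c\cap N_d$ lies in $R_c\cap R_d$. It lies in the component containing $\ell$, so its class is in $N_{c\wedge d}$. The other inclusion is clear.

For (2), let $\wt R_i$ be the convex set corresponding to $g_iN_{c_i}$. For $\{i,j,k\}=\{1,2,3\}$ choose a lift $u_i$ of $\ell$ in $\wt R_j\cap\wt R_k$. We may assume $u_i\notin\wt R_i$ for all $i$. Then the $u_i$ lie on distinct boundary geodesics and span a compact triangle $T$. The side $e_i$ opposite $u_i$ lies in $\wt R_i$. Let $H_i$ be the component of $\wt O\setminus e_i$ that misses $T$. As the $u_i$ lie on the boundary,
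\begin{equation}\label{eq:partition}
\wt O=T\sqcup H_1\sqcup H_2\sqcup H_3.
\end{equation}

It suffices to find a point $z\in T\cap\wt R_1\cap\wt R_2\cap\wt R_3$. Indeed, we may then take $z$ interior and not a cone point. The segments from $z$ to the $u_i$ show that $\pi(z)$ satisfies the hypothesis of Lemma~\ref{lem:plane}. Perturb the resulting path off the marked points and lift it starting at $z$. It stays in every $\wt R_i$, so it ends at a common element of the cosets.

Suppose there is no such point. The set $T\setminus\wt R_i$ is a closed corner of $T$ at $u_i$, cut off by a lift $\gamma_i$ of $c_i$. The three corners cover $T$. The corner at $u_k$ misses $e_k$, so the other two overlap on $e_k$. Thus $\gamma_i$ meets $e_k$ inside the corner at $u_j$, and meets $e_j$ outside it. It follows that $\gamma_1,\gamma_2,\gamma_3$ meet pairwise.

Orient $\partial T$ counterclockwise, using the orientation lifted from $\C$. Each $\pi(e_i)$ is a loop in $\C$ based at $\ell$. For generic $z\in\wt O$, let $\omega_i(z)$ be its winding number about $\pi(z)$. Write $[\,\cdot\,]$ for the indicator of a statement. Since $\pi$ is an orientation-preserving branched covering, the argument principle gives
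\begin{equation}\label{eq:degree}
\omega_1(z)+\omega_2(z)+\omega_3(z)=\sum_{h\in N}[z\in hT].
\end{equation}
The arc $c_i$ misses $\pi(e_i)$ and reaches $\partial\D$. So $\gamma_i$ misses every translate of $e_i$, and $\omega_i=0$ on $\gamma_i$. Moreover, $\omega_i$ drops by one each time we cross a translate $he_i$ into $hH_i$. Following a generic path from $\gamma_i$ to $z$, we get
\begin{equation}\label{eq:jump}
\omega_i(z)=\sum_{h\in N}\bigl([\gamma_i\subseteq hH_i]-[z\in hH_i]\bigr).
\end{equation}
These sums have finitely many nonzero terms, as $N$ acts properly. Subtracting the three equations \eqref{eq:jump} from \eqref{eq:degree} and using \eqref{eq:partition} yields
$$\sum_{h\in N}\bigl(1-\#\{i:\gamma_i\subseteq hH_i\}\bigr)=0.$$
Every term is nonnegative, because the $\gamma_i$ meet pairwise while $hH_1,hH_2,hH_3$ are disjoint. The term $h=1$ equals $1$, because each $\gamma_i$ meets $T$. This is a contradiction.
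\end{proof}

\subsection{Verifying Haettel's criterion}
We recall the standard description of $\F_\cb$ for a finite reflection arrangement $\cb$; see \cite{Del,CD}. The Artin group acts on $\F_\cb$ with a closed chamber as strict fundamental domain. The stabilizer of a point of that chamber is generated by the standard generators whose walls contain the point.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Types $B$ and $D$.} In type $B_n$, let $\Gamma$ be the Artin group. A strict fundamental domain in $\F^1_\cb$ is
$$\Delta=\{0\le x_1\le\dots\le x_n\le1\},$$
with generators $t$ for the wall $x_1=0$ and $\sigma_j$ for the wall $x_j=x_{j+1}$. In type $D_n$, let $\Gamma$ be the extension of the Artin group by the diagram involution $t$, which acts on the chamber $\{|x_1|\le x_2\le\dots\le x_n\}$ by changing the sign of $x_1$. Then $\Delta$ is again a strict fundamental domain, with the same rule for stabilizers. Comparing presentations shows that this group is the Artin group of type $B_n$ modulo $t^2=1$, as in \cite{All02}.

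The Artin group of type $B_n$ is the semidirect product of the fundamental group of the punctured disc with $\Br_n$, where $t$ generates $N_{\kappa_1}$ \cite{CP}. So in both types $\Gamma=N\rtimes\Br_n$, with punctures in type $B$ and cone points in type $D$.

Let $v_k$ be the vertex of $\Delta$ with $k$ zero coordinates. The stabilizer of the face spanned by $\{v_k\}_{k\in I}$ is generated by $\Br_I$, together with $t$ if $0\notin I$. It therefore equals $N_{\kappa_{\min I}}\rtimes\Br_I$. Now let $\mathcal P$ be the set of pairs $(c,gN_c)$ with $c\in L_n$ and $g\in N$, ordered by
$$(c,gN_c)\preceq(d,hN_d)\iff c\ge d\ \text{ and }\ gN_c\supseteq hN_d.$$
The group $\Gamma$ acts on $\mathcal P$. Each nonempty chain is a translate of a unique chain $\{(\kappa_k,N_{\kappa_k})\}_{k\in I}$, whose stabilizer is also $N_{\kappa_{\min I}}\rtimes\Br_I$. Hence $\F^1_\cb=|\mathcal P|_\infty$.

The poset $\mathcal P$ is graded, with least element $(\kappa_n,N)$. If $(c,gN_c)$ and $(d,hN_d)$ have an upper bound, then $(c\wedge d,\,gN_c\cap hN_d)$ is their join, by Proposition~\ref{prop:helly}(1). If three elements have pairwise upper bounds, then their cosets share an element $g$ by Proposition~\ref{prop:helly}(2), and $(\kappa_0,\{g\})$ is a common upper bound. So Theorem~\ref{thm:Hae}(2) applies.

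\smallskip
\emph{Skewed type $A$.} We may assume that all $\varepsilon_i=1$. The braid arrangement in $\R^{n+1}$ is the product of a line with its slice $x_{n+1}=0$, and this slice is $\cb$. The cells for the braid arrangement are cosets of the groups $\Br_I\le\Br_{n+1}$, that is, chains of cut curves. So the points of $\F_\cb$ over $x$ are the chains in $L_{n+1}$ whose curves have on their left exactly the sets $\{p_i:x_i\le s\}$, $s\in\R$. Passing to a face deletes curves.

Triangulate $[-1,1]^n$ by the arrangement of type $B$, and lift this triangulation to $\F^1_\cb$. A vertex is then a pair $c<d$ in $L_{n+1}$ with $p=p_{n+1}$ between the two curves. Its coordinate $x_i$ is $-1$, $0$ or $1$ according as $p_i$ is left of $c$, between the curves, or right of $d$. A simplex is a nested family of such pairs. Thus $\F^1_\cb=|\mathcal Q|_\infty$, where $\mathcal Q$ is the set of these pairs, ordered by
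$$(c,d)\preceq(c',d')\iff c\le c'\ \text{ and }\ d'\le d.$$
(These pairs correspond to the projections $v^\pm$ of \cite[\S5]{GH}.)

The poset $\mathcal Q$ is graded, with least element $(\kappa_0,\kappa_{n+1})$. Two elements with an upper bound have the join $(c_1\vee c_2,\,d_1\wedge d_2)$. Suppose three elements $(c_i,d_i)$ have pairwise upper bounds. Then $c_i\le d_j$ for all $i,j$, and $p$ is left of each $d_i\wedge d_j$. By Lemma~\ref{lem:plane}, $p$ is left of $d=d_1\wedge d_2\wedge d_3$. Symmetrically, $p$ is right of $c=c_1\vee c_2\vee c_3$. Since $c\le d$, the pair $(c,d)$ is a common upper bound. So Theorem~\ref{thm:Hae}(2) applies again.
\end{proof}

\begin{remark}
In type $D_n$, deleting the least element of $\mathcal P$ gives the poset in Haettel's conjecture \cite[Conjecture 2.17]{GH}. The two properties just verified show that it is bowtie free and upward flag, so the conjecture holds for all $n$.
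\end{remark}

\begin{thebibliography}{CMS10}

\bibitem[All00]{All00} D.~Allcock, \emph{Asphericity of moduli spaces via curvature}, J. Differential Geom. \textbf{55} (2000), 441--451.

\bibitem[All02]{All02} D.~Allcock, \emph{Braid pictures for Artin groups}, Trans. Amer. Math. Soc. \textbf{354} (2002), 3455--3474.

\bibitem[All13]{All13} D.~Allcock, \emph{Completions, branched covers, Artin groups, and singularity theory}, Duke Math. J. \textbf{162} (2013), 2645--2689.

\bibitem[Bes06]{Bes} D.~Bessis, \emph{A dual braid monoid for the free group}, J. Algebra \textbf{302} (2006), 55--69.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bri73]{Bri} E.~Brieskorn, \emph{Sur les groupes de tresses}, S\'eminaire Bourbaki, Exp.~401, Lecture Notes in Math. \textbf{317}, Springer, 1973, 21--44.

\bibitem[CMS10]{CMS} F.~Callegaro, D.~Moroni and M.~Salvetti, \emph{The $K(\pi,1)$ problem for the affine Artin group of type $\wt B_n$ and its cohomology}, J. Eur. Math. Soc. \textbf{12} (2010), 1--22.

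\bibitem[CD95]{CD} R.~Charney and M.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. \textbf{8} (1995), 597--627.

\bibitem[CP05]{CP} J.~Crisp and L.~Paris, \emph{Artin groups of type $B$ and $D$}, Adv. Geom. \textbf{5} (2005), 607--636.

\bibitem[Del72]{Del} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem[Eil36]{Eil} S.~Eilenberg, \emph{Transformations continues en circonf\'erence et la topologie du plan}, Fund. Math. \textbf{26} (1936), 61--112.

\bibitem[FN62]{FN} E.~Fadell and L.~Neuwirth, \emph{Configuration spaces}, Math. Scand. \textbf{10} (1962), 111--118.

\bibitem[Fal95]{Falk} M.~Falk, \emph{$K(\pi,1)$ arrangements}, Topology \textbf{34} (1995), 141--154.

\bibitem[GH25]{GH} K.~Goldman and J.~Huang, \emph{A new class of affine $K(\pi,1)$ arrangements}, arXiv:2512.00318.

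\bibitem[GH26]{GH26} K.~Goldman and J.~Huang, \emph{Shape reduction, contractibility, and non-positive curvature for typed simplicial complexes}, arXiv:2612.30155.

\bibitem[Hae24]{Hae} T.~Haettel, \emph{Lattices, injective metrics and the $K(\pi,1)$ conjecture}, Algebr. Geom. Topol. \textbf{24} (2024), 4007--4060; arXiv:2109.07891.

\bibitem[Hua24]{Hua} J.~Huang, \emph{On spherical Deligne complexes of type $D_n$}, arXiv:2405.11374.

\bibitem[Ope26]{Ope} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PS21]{PS} G.~Paolini and M.~Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

\bibitem[Rou23]{Rou} S.~K.~Roushon, \emph{On aspherical configuration Lie groupoids}, arXiv:2309.12198.

\bibitem[Ter86]{Ter} H.~Terao, \emph{Modular elements of lattices and topological fibration}, Adv. Math. \textbf{62} (1986), 135--154.

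\end{thebibliography}

\end{document}
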